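\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\di}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}

\title[Basins of attractors of generic three-dimensional flows]
{The attractors of a $C^1$-generic three-dimensional flow attract an open dense set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^1$-generic vector field on a closed three-manifold, the basins of the hyperbolic and singular hyperbolic attractors cover an open dense set. Singularities are allowed, and no assumption is made on the number of sinks. The same holds for $C^1$-generic surface diffeomorphisms. This covers the case on which Araujo's theorem and its extensions to flows are silent, and answers a question of Bonatti and Crovisier in the dimensions where it remained open. The main tool is a perturbation that closes a recurrent orbit into a sink and brings a prescribed orbit into its basin.
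\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian three-manifold. An \emph{attractor} is a transitive compact set which is the maximal invariant set of a trapping neighborhood. Sinks, periodic or singular, count as hyperbolic attractors. An attractor with singularities is \emph{singular hyperbolic} if its singularities are hyperbolic and it has a dominated splitting $E^s\oplus E^{cu}$, where $E^s$ is a uniformly contracted line and area is uniformly expanded along $E^{cu}$. For a vector field $X$, let $\BB(X)$ be the union of the basins of all its hyperbolic and singular hyperbolic attractors. This is an open set.

\subsection*{Previous results}
Araujo \cite{A} proved that a $C^1$-generic surface diffeomorphism has either infinitely many sinks, or finitely many hyperbolic attractors whose basins have full Lebesgue measure. Arbieto, Morales and Santiago \cite{AMS} extended this to three-dimensional flows without singularities. The best result of this kind, due to Arbieto, Rojas and Santiago \cite{ARS} (see also \cite{Mo}), allows singularities:
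\begin{quote}
\emph{If a $C^1$-generic vector field $X$ on $M$ has finitely many sinks, then finitely many hyperbolic or singular hyperbolic attractors attract Lebesgue almost every point.}
\end{quote}
More is known far from homoclinic tangencies \cite{CY} and for multi-singular hyperbolic flows \cite{CWYZ}.

These results say nothing about typical orbits when there are infinitely many sinks. That case would be excluded by the $C^1$ density of singular hyperbolicity, but this is an open conjecture, which contains Smale's conjecture for surfaces (see \cite{CY}). Without a hypothesis on sinks, it was known that generic points converge to quasi-attractors \cite{MP,BC}. On surfaces, Potrie \cite{Po} showed that such a quasi-attractor is a hyperbolic attractor if it contains a dissipative periodic orbit.

Bonatti and Crovisier \cite{BC} asked whether the basins of the attractors of a $C^1$-generic system cover a dense set; see also \cite[Problem 10.35]{BDV}. The question goes back to Thom. Bonatti, Li and Yang \cite{BLY} showed that the answer is negative for diffeomorphisms in dimension at least $3$ and for flows in dimension at least $4$.

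\subsection*{New results}

\begin{thm}\label{main}
A $C^1$-generic vector field $X$ on $M$ has the following properties.
\begin{enumerate}
\item $\BB(X)$ is open and dense in $M$.
\item For Lebesgue almost every $x\notin\BB(X)$, the chain recurrence class containing $\omega(x)$ is accumulated by infinitely many sinks. If $X$ has finitely many sinks, then it has finitely many attractors and $\BB(X)$ has full measure.
\end{enumerate}
\end{thm}

\begin{cor}\label{surf}
For a $C^1$-generic diffeomorphism of a closed surface, the union of the basins of the hyperbolic attractors is open and dense.
\end{cor}

Part (1) and Corollary \ref{surf} are the main results. By \cite{BLY}, both fail in all higher dimensions. Part (2) is a localized form of the theorems of \cite{AMS,ARS} and contains them. We do not prove that $\BB(X)$ has full measure when there are infinitely many sinks.

It is classical that a dissipative set without dominated splitting gives rise to nearby sinks after perturbation. The difficulty is that the basins of these sinks may be tiny, and that a given orbit is disturbed by the perturbation before it comes near them. We therefore close an orbit and connect the given orbit to its vicinity in a single step (Section \ref{s:merge}). We then guide the given orbit along the most contracted Oseledets direction, inside tubes so thin that they meet no other orbit segment in use (Section \ref{s:capture}). The sink is created last, at a much smaller scale (Lemma \ref{trap}).

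Section \ref{s:merge} builds on Pugh's closing lemma \cite{Pu} and Hayashi's shortcuts \cite{H,BC}. The use of recurrence and the exchange of directions come from Ma\~n\'e \cite{Ma}. Turning a saddle into a sink while keeping a point in its stable set is an idea of Gourmelon \cite{Go} and Potrie \cite{Po}. The rescaling near singularities is Liao's; see \cite[\S2]{GY}.

\section{Known results that we use}

We write $\phi_t$ for the flow. A \emph{critical element} is a singularity or a periodic orbit. A \emph{class} is a chain recurrence class; it is \emph{nontrivial} if it is not a critical element. An invariant set is \emph{dominated} if the linear Poincar\'e flow has a dominated splitting over its regular points. An invariant probability measure $\mu$ of $X$ is \emph{dissipative} if $\int\di X\,d\mu\le0$.

A $C^1$-generic vector field $X$ on $M$ has the following properties.

\begin{itemize}
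\item[(F1)] $X$ is Kupka--Smale, and $\di X\ne0$ at every singularity.
\item[(F2)] A class containing a periodic saddle is its homoclinic class. If a nontrivial class contains a singularity $\sigma$, then each one-dimensional separatrix of $\sigma$ is dense in that class \cite{BC}, \cite[Lemma 2.12]{BGY}.
\item[(F3)] For a residual set of points $x$, the set $\omega(x)$ is a \emph{quasi-attractor}, that is, a class with a basis of trapping neighborhoods \cite{MP,BC}.
\item[(F4)] If $\omega(x)$ contains a critical element $\gamma$, then $x\in\overline{W^s(\gamma)}$. This holds because $\overline{W^s(\gamma)}$ is Lyapunov stable for $-X$ \cite{CMP}.
\item[(F5)] A dominated chain transitive compact invariant set without singularities is hyperbolic (\cite[Theorem B]{ARH}; for the generic form see \cite[Lemma 3.1]{BGY} and \cite[proof of Theorem 2.5]{ARS}). A dominated nontrivial class with a singularity is a singular hyperbolic attractor of $X$ or of $-X$ (\cite[Theorem A]{CY} with \cite[Theorem C]{GY}).
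\item[(F6)] The set of points whose $\omega$-limit set lies in a hyperbolic class that is not an attractor, or in a singular hyperbolic attractor of $-X$, has measure zero \cite{BR}, \cite[\S4]{AMS}, \cite[Lemma 2.4]{ARS}.
\item[(F7)] Let $U$ belong to a fixed countable basis of $M$. If $X$ is a limit of fields for which $U$ meets a periodic sink, then $U$ meets a periodic sink of $X$. The same holds with ``the basin of a periodic sink'' in place of ``a periodic sink''.
\end{itemize}
Property (F7) only says that $X$ avoids the boundaries of countably many open sets. The results of \cite{BC} are stated for diffeomorphisms; for their standard versions for flows see \cite[\S3]{GY}. The preprint \cite{CY} is needed only for classes with singularities.

We use Hayashi's connecting lemma \cite{H,WX} in the following form. If the forward orbit of $x$ accumulates on a point of $W^s(\gamma)\setminus\gamma$, where $\gamma$ is a hyperbolic critical element, then an arbitrarily $C^1$-small perturbation puts $x$ in $W^s(\gamma)$. The perturbation is supported near a compact orbit arc in $W^s(\gamma)\setminus\gamma$.

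We also use the ergodic closing lemma \cite{Ma,W}: an ergodic measure of $X$ that is not carried by a singularity is a limit of periodic measures of fields $Y_n\to X$. The last ingredient is Araujo's observation.

\begin{lemma}[{\cite[Lemma 3.2]{AMS}}]\label{volume}
For any $C^1$ vector field and Lebesgue almost every $x$, the set $\omega(x)$ carries an ergodic dissipative measure.
\end{lemma}

\begin{proof}
The integral $\int\det D\phi_n$ is the volume of $M$. By the Borel--Cantelli lemma, almost every $x$ satisfies $\det D\phi_n(x)\le n^2$ for large $n$. By Liouville's formula, every limit of the empirical measures of $x$ is dissipative. So is one of its ergodic components.
\end{proof}

\section{Local perturbations}

\subsection{Rescaled sections}
Multiplying vector fields by a positive constant does not affect our statements. So we assume that all fields have $C^1$ norm less than a small constant depending only on $M$. Throughout, $\delta>0$ is small. An \emph{$O(\delta)$-perturbation} is one whose $C^1$ size is at most $\delta$ times a constant depending only on $M$. Smooth means $C^\infty$.

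For a regular point $z$ of a field $Y$, let $N_z=Y(z)^\perp$, and let $\DD(r)\subset N_z$ be the closed disc of radius $r$ about $0$. The rescaled linear Poincar\'e flow is
\[
\psi_t(z)=\frac{|Y(z)|}{|Y(\phi_tz)|}\,\pi\circ D\phi_t(z)\colon N_z\to N_{\phi_tz},
\]
where $\pi$ is the orthogonal projection. By our normalization, $\|\psi_t\|\le2$ for $|t|\le1$. Liouville's formula gives
\begin{equation}\label{det}
|\det\psi_t(z)|=\Big(\frac{|Y(z)|}{|Y(\phi_tz)|}\Big)^3\exp\int_0^t\di Y(\phi_uz)\,du .
\end{equation}

Suppose $Y$ is smooth. In the chart $u\mapsto\exp_z(|Y(z)|u)$, $|u|\le10$, the field $Y$ is $C^1$-close to a constant unit field, and its second derivative is bounded independently of $z$. Let $\Sigma_z$ be the image in this chart of a small disc of $N_z$; we identify $\Sigma_z$ with that disc. There are then constants $K\ge1$ and $0<\beta\le1/K$, depending on $Y$ but not on $z$, with these properties.
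\begin{itemize}
\item The holonomy $P_z$ from $\Sigma_z$ to $\Sigma_{\phi_1z}$ and its inverse are defined on $\DD(\beta)$, with second derivatives bounded by $K$. We have $P_z(0)=0$ and $DP_z(0)=\psi_1(z)$, and the transit times lie in $[0.9,1.1]$.
\item The map $\Psi_z(t,w)=\phi_t(w)$ embeds $[0,1]\times\DD(\beta)$. In the chart, its derivative is close to an isometry and its second derivative is bounded by $K$.
\end{itemize}
For $S\subset\DD(\beta)$ put $\Bx(z,S)=\Psi_z([\frac14,\frac34]\times S)$.

\begin{lemma}\label{realize}
Let $h$ be a smooth diffeomorphism of $N_z$, supported in the interior of $\DD(\beta)$, with $\|Dh-I\|\le\delta$. There is a smooth $O(\delta)$-perturbation of $Y$, supported in $\Bx(z,\supp h)$, whose holonomy from $\Sigma_z$ to $\Sigma_{\phi_1z}$ is $P_z\circ h$.
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing function $\theta$ equal to $0$ for $t\le\frac14$ and to $1$ for $t\ge\frac34$. Put $h_t=\mathrm{id}+\theta(t)(h-\mathrm{id})$ and $V(t,w)=(\partial_th_t)(h_t^{-1}w)$. Then $|V|=O(\delta\beta)$ and $|DV|=O(\delta)$. The orbits of $\partial_t+V$ are the curves $t\mapsto(t,h_t(w))$. So $Y+(\Psi_z)_*V$ has the required holonomy. The $C^1$ norm of $(\Psi_z)_*V$ is $O(|DV|+K|V|)=O(\delta)$ in the chart. The same bound holds in $M$, since a homothety does not change the size of the derivative of a vector field.
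\end{proof}

Such perturbations can be made simultaneously in any number of disjoint boxes, and the total size is still $O(\delta)$. When a base point $z$ is understood, we write $z_k=\phi_kz$, $\Sigma_k=\Sigma_{z_k}$, $P_k=P_{z_k}$ and $A_k=\psi_1(z_k)$.

\subsection{Steerable points}
A regular point $z$ of a $C^1$ field $Y$ is \emph{$(\delta,\ell)$-steerable} if, for all lines $L\subset N_z$ and $L'\subset N_{z_\ell}$, there are rotations $R_k$ of $N_{z_k}$, by angles less than $\delta$, with
\[
A_{\ell-1}R_{\ell-1}\cdots A_0R_0\,L=L' .
\]
It is \emph{$\delta$-steerable} if this holds for some $\ell\ge1$. Being $(\delta,\ell)$-steerable is an open condition on $(Y,z)$, because the last rotation can be adjusted and the set of pairs of lines is compact.

\begin{lemma}\label{steer}
An invariant set with no $\delta$-steerable point is dominated.
\end{lemma}

\begin{proof}
Let $z$ be a regular point of the set and let $m\ge1$. The point $z_{-m}$ is not $(\delta,2m)$-steerable. So there is a line at $z_{-m}$ from which some line at $z_m$ cannot be reached. For $-m<k\le m$, let $I_k$ be the set of lines at $z_k$ that can be reached from it. This is an open arc of the projective line, and $I_{k+1}$ is the image under $A_k$ of the $\delta$-neighborhood of $I_k$. No $I_k$ is the whole projective line.

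For $|k|<m$, let $I'_k$ be the closed $\delta/2$-neighborhood of $I_k$. Its length lies in $[\delta,\pi-\delta]$, and $I'_{k+1}$ contains the $\delta/2$-neighborhood of $A_kI'_k$. Letting $m\to\infty$ along a subsequence, we obtain such arcs for all $k\in\mathbb Z$. By the cone criterion, the orbit of $z$ has a dominated splitting with constants depending only on $\delta$. By uniqueness of dominated splittings, these splittings form an invariant continuous one (see \cite[Appendix B]{BDV}).
\end{proof}

\subsection{Creating a sink that catches a given point}
Let $Y$ be smooth. Let $z$ be $(\delta,\ell)$-steerable, and not periodic with period at most $\ell+2$. Put
\[
\Lambda=2^{\ell+2},\qquad \kappa=\Lambda^{-12},\qquad T(r)=\bigcup_{0\le k<\ell}\Bx(z_k,\DD(r)).
\]
A \emph{block arc} is a $Y$-orbit arc from $\DD(r)\subset\Sigma_k$ to $\Sigma_{k+1}$, where $0\le k<\ell$. We take $r\le\delta\beta$ so small that a block arc starting on $\Sigma_k$ meets only the $k$-th box. This bound on $r$ can be chosen locally constant in $z$.

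\begin{lemma}\label{trap}
Let $Z$ be a smooth field that equals $Y$ on all block arcs and for which $z$ is periodic. Let $F$ be the holonomy of $Z$ from $\Sigma_\ell$ to $\Sigma_0$ along the rest of this periodic orbit. Suppose $F$ is defined on an open set $\Omega\ni0$ by orbit arcs that avoid $T(r)$, and that:
\begin{enumerate}
\item[(i)] $|\det DF(0)|\le\kappa$;
\item[(ii)] there is a line $L\subset N_{z_\ell}$ such that for each $v\in L\cap\DD(r)$ there is $v'\in\Omega$ with $|v'-v|\le\delta|v|$ and $|F(v')|\le\kappa|v|$.
\end{enumerate}
Let $w_0\in\Sigma_0$ satisfy $|w_0|\le\kappa r$. Then there is an $O(\delta)$-perturbation of $Z$, supported in $T(r)$, for which the orbit of $z$ is a periodic sink whose basin contains $w_0$. If $w_0=0$, hypothesis (ii) is not needed.
\end{lemma}

\begin{proof}
Let $B=DF(0)$ have singular values $s_1\ge s_2$, attained on orthogonal unit vectors $e_1,e_2$. Then $s_1s_2\le\kappa$ and $s_2\le\sqrt\kappa$. By steerability, choose
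\[
J=A_{\ell-1}R^*_{\ell-1}\cdots A_0R^*_0
\]
such that $JBe_1$ is parallel to $e_2$. We have $\|J\|\le\Lambda$. In $BJB$ the term containing $s_1^2$ vanishes, so $\|(BJ)^2\|\le3\Lambda^2\kappa<\frac14$. Hence, near $0$, the map $G=F\circ J$ satisfies
\begin{equation}\label{G}
|G(u)|\le2\Lambda s_1|u|,\qquad |G^2(u)|\le|u|/2 .
\end{equation}

We use Lemma \ref{realize} in two ways.

(a) For small $\rho>0$, take $h_k=P_k^{-1}\circ A_kR_k^*$ on $\DD(2^\ell\rho)$, cut off inside $\DD(\Lambda\rho/2)$. Then $\|Dh_k-I\|=O(\delta)$. The return map on $\DD(\rho)\subset\Sigma_0$ becomes $G$, so the periodic orbit becomes a sink. This settles the case $w_0=0$.

(b) Let $0<|w|\le\kappa r$, and let a line at $z_\ell$ be given. Choose rotations so that the sequence $w^0=w$, $w^{k+1}=A_kR_kw^k$ ends at a point $v$ of that line; note that $|v|\le2^\ell|w|$. We may replace $w^\ell=v$ by any $v'$ with $|v'-v|\le\delta|v|$. In all cases $|P_k^{-1}(w^{k+1})-w^k|=O(\delta)|w^k|$. Let $h_k$ move $w^k$ to $P_k^{-1}(w^{k+1})$, with support in the disc of radius $|w^k|/2$ about $w^k$ and with $\|Dh_k-I\|=O(\delta)$. The new holonomy from $\Sigma_0$ to $\Sigma_\ell$ sends $w$ to $v'$. The supports lie in the annuli
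\[
2|w|/\Lambda\le|u|\le\Lambda|w|/2 .
\]

Suppose $w_0\ne0$. Apply (b) to $w_0$, with the line $L$ and the point $v'$ from (ii). The orbit returns to $\Sigma_0$ at a point $w_1\ne0$ with $|w_1|\le\kappa\Lambda|w_0|$. Repeat with $w_1$, and so on. The annuli of different passages are disjoint, so these perturbations do not interfere. After finitely many passages we reach a point $w$ as close to $0$ as we wish.

Apply (b) once more, to $w$ and the line of $e_2$, with $v'=v$. If $w$ is small enough, the next return $w'$ satisfies $|w'|\le s_2\Lambda|w|$. Finally apply (a) with $\rho=|w|/\Lambda^2$; its supports are disjoint from all the annuli. By \eqref{G}, the $G$-orbit of $w'$ tends to $0$, and its points have norm at most
\[
\max(1,2\Lambda s_1)\,s_2\Lambda|w|\le2\Lambda^2\sqrt\kappa\,|w|<\rho .
\]
It is therefore the true orbit of $w'$ under the new return map.
\end{proof}

\section{Closing and connecting in one step}\label{s:merge}

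The next lemma concerns only linear maps. In the application, $p_1,\dots,p_m$ are the successive visits of one orbit to a rectangle $D$, and $q$ is the first return of another point $y$. The perturbation makes $y$ periodic. It also brings the first orbit, after some shortcuts, very close to $y$ compared with the \emph{short} side of $D$.

\begin{lemma}\label{merge}
Let $B_k\colon E\to E_k$, $k\ge1$, be linear isomorphisms of Euclidean planes, and let $\delta,\eta\in(0,1)$. There are an integer $N$ and an open rectangle $D\subset E$, centered at $0$ and with both half-sides at least $1$, with the following property.

Let $y,q\in0.9D$, and let $p_1,\dots,p_m\in D$ with $p_m\in0.9D$. Then there are smooth diffeomorphisms $h_1,\dots,h_N$, compactly supported in $D$, with $\|D(B_kh_kB_k^{-1})-I\|\le\delta$, such that $H=h_1\circ\dots\circ h_N$ satisfies:
\begin{enumerate}
\item $H(q)=y$;
\item for some indices $i_0=1,i_1,\dots,i_t$,
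\[
H(p_{i_j})=p_{i_{j+1}-1}\notin0.92D\quad(0\le j<t),\qquad |H(p_{i_t})-y|\le\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta=100/\delta$, and let $n_0$ be the absolute constant found in Step 3. Choose $\vartheta>0$ with
\begin{equation}\label{theta}
100\,\vartheta\,(\Theta+2)^{2n_0}\le10^{-5}\delta .
\end{equation}
Choose $0<\eta'<\eta/2$ so small that any translation by at most $\eta'$ of a disc of radius $\eta'$ extends to a diffeomorphism $h_1$, supported in the concentric disc of radius $0.01$, with $\|D(B_1h_1B_1^{-1})-I\|\le\delta$. We call $k$ the \emph{level}. Levels are traversed in decreasing order.

\medskip\noindent\emph{Step 1: the rectangle.}
Let $e_k$ be a unit vector most contracted by $B_k$. Let $e$ be a limit point of $(e_k)$, and $e^\perp$ a unit vector orthogonal to $e$. For $R\ge1$, write $(a,b)$ for the vector $aRe+be^\perp$, and put $\|(a,b)\|=\max(|a|,|b|)$. Let $D$ be the open unit ball of this norm. Define Euclidean norms
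\[
|v|_k=\frac{|B_kv|}{\min_{\|u\|=1}|B_ku|},\qquad\text{so that }|v|_k\ge\|v\| .
\]
We must make $h_k-\mathrm{id}$ a $\delta$-Lipschitz map for $|\cdot|_k$. We now choose $R$ and vectors $v_k$ with $|v_k|_k\le1$.

Take $n_2\ge2/\vartheta$ with $2(1-\vartheta)^{n_2}<\eta'/2$. Call the levels $2,\dots,n_2+1$ \emph{late}. At a late level let $v_k=e^\perp+t_ke$, with $t_k$ chosen so that $B_kv_k\perp B_ke$. Then
\[
|B_k(a,b)|^2=b^2|B_kv_k|^2+(aR-t_kb)^2|B_ke|^2 .
\]
So $|v_k|_k=1$ when $R$ is large. Fix such an $R$ with $|t_k|/R\le10^{-3}$ at all late levels. Thus $v_k=(t_k/R,1)$.

Next take $n_1\ge2R/\vartheta$ with $3R(1-\vartheta/R)^{n_1}<\min(\eta'/2,10^{-3})$. Choose $n_1$ levels $k>n_2+1$, called \emph{early}, at which $e_k$ is very close to $e$; Step 2 specifies how close. At these levels put $v_k=e_k$. Then $|v_k|_k\le1$, because $\|u\|=1$ implies $|u|\ge1$. Let $N$ be the largest early level. At all other levels in $[2,N]$ put $v_k=0$.

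\medskip\noindent\emph{Step 2: two kinds of motion.}
The average of $Rv_k$ over the early levels is close to $(1,0)$, and the average of $v_k$ over the late levels is close to $(0,1)$. Expanding in these two averages, we can write any $w\in E$ as
\begin{equation}\label{path}
w=\sum_{k=2}^Nc_kv_k,\qquad |c_k|\le\vartheta\|w\|,\qquad \sum_k\|c_kv_k\|\le3\|w\| .
\end{equation}

For the second kind of motion, put $f_k(w)=w-\vartheta\, l_k(w-y)\,v_k$, where $l_k$ is the following linear form. At late levels, $l_k(a,b)=b$. In coordinates centered at $y$, the composition of the late maps is then
\[
(a,b)\mapsto\big(a+\zeta b,\ (1-\vartheta)^{n_2}b\big)\qquad\text{for some }|\zeta|\le10^{-3}.
\]
At the other levels, $l_k(a,b)=a+\zeta b$. For the norm $|\cdot|_k$, the map $f_k-\mathrm{id}$ is $2\vartheta$-Lipschitz, and it is bounded by $3\vartheta$ on $D$.

Suppose first that every early $v_k$ equals $e=(1/R,0)$. Then each early map fixes $b$ and multiplies $a+\zeta b$ by $1-\vartheta/R$. So $f_2\circ\dots\circ f_N$ is
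\[
(a,b)\mapsto\big((1-\vartheta/R)^{n_1}(a+\zeta b),\ (1-\vartheta)^{n_2}b\big).
\]
During the early levels, $a$ moves monotonically toward $-\zeta b$. During the late levels, $|a|\le0.005$ and $b$ moves monotonically toward $0$. Returning to coordinates centered at $0$, we conclude:
\begin{itemize}
\item[$(*)$] for $w\in\overline D$, the successive images of $w$ under $f_N,\dots,f_2$ have $\|\cdot\|$-norm less than $\max(\|w\|,0.9)+0.01$, and the last one is at Euclidean distance less than $\eta'$ from $y$.
\end{itemize}
Since $n_1$ is already fixed, $(*)$ remains true, for all $y\in0.9D$, if the early $e_k$ are close enough to $e$. This completes the choice of $N$ and $D$.

\medskip\noindent\emph{Step 3: strands.}
Put $d(w)=1-\|w\|$. We define sequences $w_N,\dots,w_1$ in $D$, called \emph{strands}. Start with $i=1$.
\begin{itemize}
\item If $\|p_i\|\le0.95$, define the \emph{final} strand by $w_N=p_i$ and $w_{k-1}=f_k(w_k)$, and stop.
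\item Otherwise let $j\ge i$ be the last index with $\|p_j-p_i\|\le d(p_i)/100$. Then $j<m$. Use \eqref{path} to define an \emph{outer} strand from $w_N=p_i$ to $w_1=p_j$, with $w_{k-1}=w_k+c_kv_k$. Continue with $i=j+1$.
\end{itemize}
An outer strand stays within $0.03\,d(p_i)$ of its starting point $p_i$, so its points have norm greater than $0.94$. Every strand satisfies
\[
|w_{k-1}-w_k|_k\le100\,\vartheta\, d(w_k).
\]

Fix $w\in D$, and consider the outer strands meeting the $\|\cdot\|$-ball of radius $d(w)/2$ about $w$. Their starting points $p$ satisfy $\|p-w\|\le d(w)$ and $d(p)\ge d(w)/3$. By the choice of last indices, these points are $d(w)/300$-separated. Hence at most $n_0$ strands meet this ball, counting the final one, where $n_0$ is an absolute constant.

\medskip\noindent\emph{Step 4: clusters.}
Fix a level $k\in[2,N]$. We group the strands into clusters according to their points $w_k$, measuring distances by $|\cdot|_k$. Each cluster $c$ carries a number $\rho(c)$. Start with singletons and $\rho=100\vartheta d(w_k)$. Whenever two clusters $c,c'$ are at distance less than $\Theta\max(\rho(c),\rho(c'))$, merge them and give the union the number $(\Theta+2)\max(\rho(c),\rho(c'))$.

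By induction, $\rho(c)$ bounds the diameter of $c$ and the step $|w_{k-1}-w_k|_k$ of each member, and
\[
\rho(c)\le100\,\vartheta\,(\Theta+2)^{\#c-1}\max_cd .
\]
Suppose two clusters with at most $n_0$ members each are merged. By \eqref{theta}, the union lies in the ball of radius $d(w)/2$ about its point $w$ with largest $d$. So the union again has at most $n_0$ members. When the process stops, we therefore have
\begin{equation}\label{cluster}
\operatorname{dist}(c,c')\ge\Theta\max(\rho(c),\rho(c'))\quad(c\ne c'),\qquad
\rho(c)\le10^{-4}\delta\,\min_cd .
\end{equation}

\medskip\noindent\emph{Step 5: shortcuts.}
Form a directed graph whose vertices are the pairs (level, cluster). For each strand and each $k\ge3$, draw an edge from its cluster at level $k$ to its cluster at level $k-1$. For each outer strand, draw an edge from its cluster at level $2$ to the cluster of the next strand at level $N$. There is a path from the first strand at level $N$ to the final strand at level $2$. Choose such a path with no repeated vertex.

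At a vertex $(k,c)$ of the path, we arrive along a strand $w$ and leave along a strand $w'$. At the first vertex $w$ is the first strand, and at the last vertex $w'$ is the final strand. Prescribe
\[
h_k(w_k)=w'_{k-1}.
\]
This displacement is at most $2\rho(c)$. Put also $q_N=q$ and $q_{k-1}=f_k(q_k)$, and prescribe $h_k(q_k)=q_{k-1}$. Finally prescribe $h_k=\mathrm{id}$ outside $(1-d_0)D$, where $2d_0$ is the least value of $d$ at the finitely many points just used.

The prescribed displacement is $\delta/10$-Lipschitz for $|\cdot|_k$. There are four comparisons to make.
\begin{itemize}
\item For two different clusters, the ratio is at most $4/\Theta$, by \eqref{cluster}.
\item For a point outside $(1-d_0)D$, use the second part of \eqref{cluster}, or $d(q_k)\ge0.09$.
\item If a cluster contains an outer strand, it is at distance at least $0.02$ from $q_k$. The two displacements add up to at most $3\cdot10^{-4}\delta$.
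\item If a cluster consists of the final strand alone, its point and $q_k$ are both moved by $f_k$.
\end{itemize}
Make the displacement constant on tiny discs around the finitely many points, which at most doubles the Lipschitz constant. Extend it by Kirszbraun's theorem and mollify. This gives $h_N,\dots,h_2$.

By $(*)$, both $q_1$ and the end of the final strand are within $\eta'$ of $y$. Let $h_1$ translate the $\eta'$-disc about $y$ by $y-q_1$, with support in $0.92D$. It fixes the ends of the outer strands. Then $H(q)=y$, and the chosen path gives (2).
\end{proof}

\section{Capturing an orbit}\label{s:capture}

We treat in turn a nonperiodic measure, a periodic orbit and a singularity.

\begin{prop}\label{aper}
Let $Y$ be smooth. Let $\mu$ be an ergodic dissipative measure, not carried by a critical element, whose support contains a $(\delta,\ell)$-steerable point. Let $U$ be a neighborhood of a point $x$ with $\supp\mu\subset\omega(x)$. Then, for some $O(\delta)$-perturbation of $Y$, the set $U$ meets the basin of a periodic sink.
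\end{prop}

\begin{proof}
\emph{Step 1: constants.}
The measure $\mu$ gives no mass to singularities or periodic points. By \eqref{det} and recurrence, the two Lyapunov exponents of $\psi$ add up to $\int\di Y\,d\mu\le0$. So the smaller one, $\lambda$, lies in $[-\log2,0]$. Put $\eps=\delta/12$.

For $C\ge1$, let $\mathcal G$ be the set of regular points $y\in\supp\mu$ for which there is a unit vector $\xi\in N_y$ such that, for all integers $0\le j\le k$,
\begin{equation}\label{pesin}
\|\psi_{j-k}(\phi_ky)\|\le Ce^{-\lambda(k-j)+\eps k},\qquad
|\psi_k(y)\xi|\le Ce^{(\lambda+\eps)k},\qquad
|\det\psi_k(y)|\le Ce^{\eps k}.
\end{equation}
By Oseledets' theorem with tempered constants, almost every point satisfies \eqref{pesin} for some $C$. Moving $y$ along the flow for a time at most $1$ changes $C$ by a bounded factor.

We can therefore fix $C$ and a nonperiodic $(\delta,\ell)$-steerable point $z\in\supp\mu$ with two properties. Its forward orbit is dense in $\supp\mu$. Moreover, $\mathcal G$ has positive $\nu$-measure in every neighborhood of $z$ in $\Sigma_z$, where $\nu$ is the transverse measure defined locally by $\mu=\nu\times dt$.

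With $\kappa$ as in Lemma \ref{trap}, put
\[
c=\frac1{1000\,C},\qquad c'=\frac c{4^\ell C},\qquad \eta=\frac{\kappa c'}2 .
\]
Apply Lemma \ref{merge} to $B_k=\psi_{-k}(z)$. We obtain $N$ and a rectangle $D\subset N_z$.

\medskip\noindent\emph{Step 2: a good return.}
For a rectangle $\Delta=z'+sD\subset\Sigma_z$, write $t\Delta=z'+tsD$. We claim that there are such rectangles, arbitrarily small and close to $z$, containing a point $y\in\mathcal G\cap0.9\Delta$ whose first return $q$ to $1.01\Delta$ lies in $0.9\Delta$.

By the Besicovitch differentiation theorem, $\nu$-almost every $z'\in\mathcal G$ is a $\nu$-density point of $\mathcal G$ for the rectangles $z'+sD$, and satisfies $\liminf_{s\to0}\nu(z'+sD)/s^2>0$. Since $(0.9/1.01)^2>3/4$, there are then arbitrarily small $s$ with
\[
\nu(0.9\Delta)\ge\tfrac34\,\nu(1.01\Delta),\qquad \nu(\mathcal G\cap1.01\Delta)>\tfrac12\,\nu(1.01\Delta).
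\]
The first return map to $1.01\Delta$ preserves $\nu$. So the three requirements on $y$ exclude a proportion less than $\frac12+\frac14+\frac14$. This proves the claim.

Let $\tau$ be the return time of $y$, and put $n=\lfloor\tau\rfloor-N-5$. As $\Delta$ shrinks to $z$, we have $n\to\infty$, and $y$ is $(\delta,\ell)$-steerable. Below, $\Delta$ is taken as close to $z$ as needed, and $K'$ denotes constants independent of $\Delta$.

\medskip\noindent\emph{Step 3: closing and connecting.}
Suppose first that $x\notin\supp\mu$. All our perturbations will lie in a small neighborhood of $\supp\mu$ that does not contain $x$. Since $y\in\omega(x)$, the forward orbit of $x$ visits $\Delta$ at successive points $p_1,\dots,p_m$, with $p_m\in0.9\Delta$.

Apply Lemma \ref{merge}, rescaled from $D$ to $\Delta$. Transport $h_k$ to $\Sigma_{\phi_{-k}z}$ by the holonomy of $Y$. The derivative of this holonomy on $\Delta$ tends to $B_k$ as $\Delta$ shrinks to $z$. So the transported map has derivative $2\delta$-close to the identity. Lemma \ref{realize} gives an $O(\delta)$-perturbation $Z_1$, supported in the \emph{tower} $\phi_{[-N-1,0]}(\overline\Delta)$. An orbit entering the tower that would have left it at $p\in\Delta$ now leaves it at $H(p)$.

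Thus $y$ is periodic for $Z_1$, and the orbit of $x$ reaches a point of $\Delta$ within $\eta s$ of $y$. Call the orbit of $x$ up to this moment the \emph{transient}. Outside the tower, the transient consists of the initial $Y$-arc from $x$ and of $Y$-arcs starting in $\Delta\setminus0.92\Delta$. At its end, the orbit crosses $\Sigma_y$ at a point $w_0$ with
\[
|w_0|\le2\eta s=\kappa r,\qquad\text{where }r=c's .
\]

If $x\in\supp\mu$, apply Lemma \ref{merge} with $m=1$ and $p_1=q$. The forward orbit of $z$ meets $U$, and hence so does the periodic orbit of $y$. In this case we take $w_0=0$, and there is no transient.

\medskip\noindent\emph{Step 4: thin boxes.}
From now on, $\Sigma_k$, $P_k$ and $A_k$ refer to the points $y_k=\phi_ky$ of the $Y$-orbit of $y$. Put
\[
r_k=cs\,e^{(\lambda-10\eps)k},\qquad \mathcal B_k=\Bx(y_k,\DD(2r_k)),\qquad 0\le k\le n .
\]
Take $u_k\in\DD(2r_k)\subset\Sigma_k$, and pull it back by $u_j=P_j^{-1}(u_{j+1})$. We claim that
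\begin{equation}\label{pull}
|u_j|\le4Ccs\,e^{\lambda j-9\eps k}\qquad(0\le j\le k).
\end{equation}
Indeed, $u_j=\psi_{j-k}(y_k)u_k+\sum_{i=j}^{k-1}\psi_{j-i}(y_i)g_i$, with $|g_i|\le K|u_{i+1}|^2$. By \eqref{pesin}, the first term is at most half of the bound in \eqref{pull}. By downward induction on $j$, and because $\lambda\le0$, the sum is at most
\[
k\,CK(4Ccs)^2e^{\lambda j-17\eps k}.
\]
For small $s$, this is less than the other half, uniformly in $k$. This proves \eqref{pull}.

Consider the $Y$-arc that starts on $\Sigma_z$ near $y$, follows $u_0,\dots,u_k$, and then continues for $N+2$ units of time. Call it a \emph{$k$-arc}. By \eqref{pull}, it starts in $0.91\Delta$ and stays within $K'se^{-9\eps k}$ of $\phi_{[0,k+N+3]}(y)$.

\emph{A $k$-arc does not return to $\overline\Delta$.} Suppose $k$ exceeds a suitable constant $k_0$, independent of $\Delta$. Then a return would force the orbit of $y$ to return to $1.01\Delta$ before time $\tau$, because the half-sides of $\Delta$ are at least $s$. For $k\le k_0$, a return is impossible because $z$ is not periodic and $\Delta$ is close to $z$.

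It follows that each $\mathcal B_k$ is disjoint from the tower. Moreover, the backward $Y$-orbit of a point of $\mathcal B_k$, up to its first intersection with $\overline\Delta$, is the beginning of a $k$-arc. This has two consequences.
\begin{itemize}
\item The boxes $\mathcal B_k$ are pairwise disjoint, and a $k$-arc can meet $\mathcal B_j$ only between times $\frac14$ and $\frac34$ after its crossing of $\Sigma_j$. Indeed, the starting point in $\Delta$ determines the successive crossing times, and these differ by at least $0.9$. The same holds for the orbit of $y$ up to time $\tau$.
\item The transient meets no $\mathcal B_k$. Its arcs that start on $\Delta$ start outside $0.92\Delta$. Its initial arc has not yet met $\Delta$, and $x$ lies on no $k$-arc.
\end{itemize}

\medskip\noindent\emph{Step 5: contraction.}
For $\ell\le k<n$, take $h_k=P_k^{-1}\circ(e^{-\delta}A_k)$ on $\DD(r_k)$, cut off inside $\DD(2r_k)$. Realize these maps in the boxes $\mathcal B_k$, and add the perturbations to $Z_1$. The result $Z$ is an $O(\delta)$-perturbation of $Y$ with the same periodic orbit and the same transient.

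We check the hypotheses of Lemma \ref{trap} at the base point $y$. For $k\le\ell$ we have $r\le r_k$. So by Step 4, $Z=Y$ on the block arcs, and the transient avoids $T(r)$.

Let $L$ be the line of $\psi_\ell(y)\xi$, and let $v\in L\cap\DD(r)$. By induction on $k\in[\ell,n]$, the $Z$-orbit of $v$ crosses $\Sigma_k$ at $e^{-\delta(k-\ell)}\psi_{k-\ell}(y_\ell)v$. The induction continues because, by \eqref{pesin}, this point has norm at most
\[
4^\ell Ce^{(\lambda-11\eps)k}|v|<r_k .
\]
By Step 4, this arc avoids $T(r)$. The remaining passage, from $\Sigma_n$ back to $\Sigma_0$, stays near $\phi_{[-N-7,0]}(z)$. So it also avoids $T(r)$, and its derivative is bounded by $K'$. Hence
\[
|F(v)|\le K'e^{-11\eps n}|v|,\qquad |\det DF(0)|\le K'e^{(\eps-2\delta)n}.
\]
For large $n$, hypotheses (i) and (ii) hold, with $v'=v$. Lemma \ref{trap} makes the orbit of $y$ a sink whose basin contains $w_0$. This basin meets $U$.
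\end{proof}

\begin{prop}\label{per}
Given $\delta$ and $\ell$, there is $\tau_0$ with the following property. Let $\gamma$ be a hyperbolic periodic orbit of a $C^1$ field $Y$, of period $\tau>\tau_0$, along which the mean of $\di Y$ is less than $\delta$. Suppose $\gamma$ contains a $(\delta,\ell)$-steerable point, and $W^s(\gamma)$ meets an open set $U$. Then some $O(\delta)$-perturbation of $Y$ has a periodic sink, as close to $\gamma$ as we wish, whose basin meets $U$.
\end{prop}

\begin{proof}
We may assume that $\gamma$ is not a sink. The hypotheses are open, so we may assume that $Y$ is smooth. Take the steerable point as base point, and put $n=\lfloor\tau\rfloor$. After a further arbitrarily small perturbation (Lemma \ref{realize}), the successive holonomies between $\Sigma_0,\dots,\Sigma_{n-1},\Sigma_0$ are linear near $0$. Fix $x\in U\cap W^s(\gamma)$. If $x\notin\gamma$, then $\gamma$ is a saddle, and all late crossings of the orbit of $x$ lie on the stable lines in these linear regions.

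For $\ell\le k<n$, realize a radial contraction $h_k$ of $\Sigma_k$ that equals $e^{-\delta}\mathrm{id}$ near $0$ and has $\|Dh_k-I\|=O(\delta)$. Take the supports so small that they meet only those late crossings. Radial maps preserve the stable lines, so the orbit of $x$ still converges to $\gamma$ along them.

The holonomy $F$ from $\Sigma_\ell$ to $\Sigma_0$ is now linear near $0$, and by \eqref{det}
\[
|\det F|\le4^\ell e^{\delta\tau-2\delta(n-\ell)} .
\]
In the saddle case, its norm on the stable line $L$ is at most $2^\ell e^{-\delta(n-\ell)}$. Choose $\tau_0>\ell+2$ so that both bounds are at most $\kappa^2$.

If $x\in\gamma$, apply Lemma \ref{trap} with $w_0=0$. Otherwise let $w$ be a very late crossing of $\Sigma_0$ by the orbit of $x$, let $w_0$ be the next one, and put $r=|w|/\Lambda$. The orbit of $x$ avoids $T(r)$ until it reaches $w_0$, and $|w_0|\le2^\ell\kappa^2|w|\le\kappa r$. So Lemma \ref{trap} applies.
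\end{proof}

\begin{prop}\label{sing}
Let $\sigma$ be a hyperbolic singularity of a $C^1$ field $Y$, with $\di Y(\sigma)<0$. Suppose $\sigma$ has a homoclinic orbit $\Gamma$ through a $(\delta,\ell)$-steerable point $z$. Then some $O(\delta)$-perturbation of $Y$ has a periodic sink, passing as close to $z$ as we wish, whose basin meets $W^u(\sigma)$.
\end{prop}

\begin{proof}
Approximate $Y$ by a smooth field that is linear in a chart at $\sigma$, and restore the homoclinic orbit by a small push near one of its points. So we may assume that $Y$ is smooth, with flow $(u,v)\mapsto(e^{tS_+}u,e^{tS_-}v)$ near $\sigma=0\in E^u\times E^s$. Let $(u_0,0)$ and $(0,v_0)$ be points of $\Gamma$ close to $\sigma$.

For large $t$, the point $a_t=(e^{-tS_+}u_0,v_0)$ flows in time $t$, inside the chart, to $b_t=(u_0,e^{tS_-}v_0)$. Put $\rho_t=\|e^{tS_-}\|$. Following $\Gamma$, the orbit of $a_t$ comes from a point $y_t\in\Sigma_z$, and the orbit of $b_t$ goes on to a point $q_t\in\Sigma_z$. We have $y_t\to0$ and $|q_t|=O(\rho_t)$.

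Use Lemma \ref{realize}, in a fixed small box at $\phi_{-1}z$, to compose the holonomy to $\Sigma_z$ with the translation by $y_t-q_t$ near $0$. This gives fields $Z_t\to Y$ for which $y_t$ is periodic. The orbit leaving $\sigma$ along $\Gamma$ now reaches $\Sigma_z$ at $y_t-q_t$. So it crosses $\Sigma_{y_t}$ at a point $w_0$ with $|w_0|=O(\rho_t)$.

We apply Lemma \ref{trap} at the base point $y_t$, with $r$ a fixed multiple of $\rho_t$ such that $|w_0|\le\kappa r$. The past of $w_0$, and the arcs defining $F$ below, stay close to $(\Gamma\cup\{\sigma\})\setminus\phi_{(0,\ell)}(z)$. So they avoid $T(r)$. Hypothesis (i) holds for large $t$, since $|\det DF(0)|=O(e^{t\di Y(\sigma)})$. For (ii) we find a curve $W$ through $a_t$ that is strongly contracted.

\emph{Suppose $\dim E^s=2$.} Fix $v_1\in E^s$ not parallel to $S_-v_0$, and let $W(\theta)=(e^{-tS_+}u_0,\,v_0+\theta v_1)$. This is a straight segment, uniformly transverse to the flow. In time $t$, the point $W(\theta)$ flows to within $O(\rho_t|\theta|)$ of $b_t$.

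\emph{Suppose $\dim E^s=1$.} Let $W(\theta)=(e^{-(t+\theta)S_+}u_0,\,v_0)$, for $|\theta|\le1$. This curve lies in the transversal $\{v=v_0\}$. The point $W(\theta)$ flows to $(u_0,e^{(t+\theta)S_-}v_0)$, again within $O(\rho_t|\theta|)$ of $b_t$. Put $m_t=|W'(0)|$; then $|W''|=O(m_t)$. The real part of each eigenvalue of $S_+$ is less than $\operatorname{tr}S_+<-S_-$, so $\rho_t=o(m_t)$. The piece of $W$ of length $O(\rho_t)$ around $a_t$ therefore corresponds to $\theta=o(1)$.

In both cases, on the piece of $W$ of length $O(\rho_t)$ around $a_t$, the tangent direction varies by $o(1)$, and distances to $a_t$ are contracted by a factor $o(1)$. The holonomies from $\Sigma_\ell$ to a transversal at $a_t$, and from a transversal at $b_t$ to $\Sigma_0$, take bounded time and have bounded $C^2$ norms, as do their inverses. Pull $W$ back to $\Sigma_\ell$, and let $L$ be its tangent line at $0$. Then (ii) holds for large $t$, with $v'$ on this curve. Lemma \ref{trap} finishes the proof.
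\end{proof}

\section{Proof of the main results}

Let $X$ satisfy (F1)--(F7). Call a class \emph{wild} if it is nontrivial and not dominated. By (F1) and (F5), a class that is not wild is a hyperbolic basic set, a hyperbolic singularity, or a singular hyperbolic attractor of $\pm X$. In particular it is locally maximal.

\begin{lemma}\label{cases}
Let $Q$ be a wild class and let $\delta>0$. Then $Q$ contains a $\delta$-steerable point $z$, and one of the following holds.
\begin{enumerate}
\item[(a)] $Q$ contains a singularity $\sigma$ with $\di X(\sigma)<0$. Arbitrarily small perturbations of $X$ have a homoclinic orbit of $\sigma$ passing arbitrarily close to $z$.
\item[(b)] $Q$ contains periodic saddles of arbitrarily large period, with mean divergence less than $\delta$, passing arbitrarily close to $z$.
\item[(c)] No dissipative measure on $Q$ is carried by a critical element, and the support of each one contains a $\delta$-steerable point.
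\end{enumerate}
\end{lemma}

\begin{proof}
The point $z$ exists by Lemma \ref{steer}.

Suppose $Q$ contains a singularity $\sigma$ of negative divergence. As $Q$ is nontrivial, it meets both $W^s(\sigma)\setminus\{\sigma\}$ and $W^u(\sigma)\setminus\{\sigma\}$. By (F2), a one-dimensional separatrix of $\sigma$ passes as close to $z$ as we wish, and then accumulates on the other invariant manifold of $\sigma$. The connecting lemma, applied to $X$ or $-X$, creates a homoclinic orbit without changing this first arc. This is (a).

Suppose $Q$ contains a periodic orbit $\gamma$ of mean divergence less than $\delta$. Then $\gamma$ is a saddle and $Q$ is its homoclinic class. Take a transverse homoclinic orbit of $\gamma$ passing close to $z$. The associated horseshoe contains periodic orbits that follow it once and otherwise stay near $\gamma$ for an arbitrarily long time. This is (b).

Suppose neither holds. By (F1), no critical element of $Q$ carries a dissipative measure. Every dissipative measure has a dissipative ergodic component inside its support, so it suffices to prove (c) for an ergodic $\mu$. If $\supp\mu$ contains a singularity, it contains one of its one-dimensional separatrices. Then $\supp\mu=Q\ni z$ by (F2). If $\supp\mu$ contains no singularity and no $\delta$-steerable point, it is hyperbolic by Lemma \ref{steer} and (F5). Shadowing then gives periodic orbits in $Q$ whose mean divergence tends to $\int\di X\,d\mu\le0$, which we have excluded. So (c) holds.
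\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Suppose a nonempty set $U$ of the countable basis misses $\BB(X)$. By (F3), choose $x\in U$ such that $Q=\omega(x)$ is a quasi-attractor. If $Q$ were not wild, it would be locally maximal and so would attract an open set. By (F6), it would then be a hyperbolic or singular hyperbolic attractor, and $x$ would lie in $\BB(X)$. So $Q$ is wild.

We show that, for every small $\delta$, some $O(\delta)$-perturbation of $X$ has a periodic sink whose basin meets $U$. By (F7), this is a contradiction. We follow the cases of Lemma \ref{cases}.

\emph{Case (a).} By (F4), $W^s(\sigma)$ meets $U$. This persists in a neighborhood of $X$, and since there are finitely many singularities we may assume that it persists under our $O(\delta)$-perturbations. Proposition \ref{sing} gives such a perturbation with a periodic sink whose basin meets $W^u(\sigma)$. By the inclination lemma, the forward orbit of $U$ accumulates on every point of $W^u(\sigma)$. So $U$ meets this basin.

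\emph{Case (b).} By (F4), the stable manifold of each of these saddles meets $U$. Proposition \ref{per} applies.

\emph{Case (c).} Let $W_n$ be trapping neighborhoods shrinking to $Q$. Choose smooth Kupka--Smale fields $Y_n\to X$ such that the $Y_n$-orbits of all points near $x$ eventually stay in $W_n$. By Lemma \ref{volume}, there are points $x_n\in U$ and ergodic dissipative measures $\mu_n$ of $Y_n$ with
\[
\supp\mu_n\subset\omega_{Y_n}(x_n)\subset\overline{W_n}.
\]
Pass to a subsequence such that $\mu_n\to\mu$. Then $\mu$ is a dissipative measure of $X$ on $Q$. By (c), $\supp\mu$ contains a $(\delta,\ell)$-steerable point for some $\ell$. By openness, $\supp\mu_n$ contains a $(\delta,\ell)$-steerable point of $Y_n$ for large $n$. In particular, $\mu_n$ is not carried by a singularity.

If infinitely many $\mu_n$ are not periodic, apply Proposition \ref{aper} to one of them with $n$ large. Otherwise, for large $n$, the measure $\mu_n$ is carried by a hyperbolic periodic orbit $\gamma_n\subset\omega_{Y_n}(x_n)$. The periods tend to infinity, since $\mu$ is not carried by a critical element. Either $x_n\in W^s(\gamma_n)$, or the orbit of $x_n$ accumulates on a point of $W^s(\gamma_n)\setminus\gamma_n$. In the second case, the connecting lemma puts $x_n$ in $W^s(\gamma_n)$ by an arbitrarily small perturbation. Now apply Proposition \ref{per}.
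\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
We first show that a wild class $Q$ carrying a dissipative measure is accumulated by infinitely many sinks.

For each $\delta$, some $O(\delta)$-perturbation has a periodic sink passing within $\delta$ of $Q$. In cases (a) and (b) of Lemma \ref{cases}, this follows from Propositions \ref{sing} and \ref{per}, with $U=M$. In case (c), apply the ergodic closing lemma to an ergodic dissipative measure on $Q$. We obtain periodic orbits of nearby fields, which we may take hyperbolic. Their periods tend to infinity, their mean divergence is eventually less than $\delta$, and they pass through $(\delta,\ell)$-steerable points near $Q$ for a fixed $\ell$. So Proposition \ref{per} applies again.

Letting $\delta\to0$ and using (F7), we find a point of $Q$ in the closure of the union of the sinks of $X$. As $Q$ is disjoint from every sink, infinitely many sinks accumulate on it.

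By Lemma \ref{volume}, for almost every $x$ the class containing $\omega(x)$ carries a dissipative measure. By (F6), this class is wild for almost every $x\notin\BB(X)$. This proves the first assertion. It also shows that $\BB(X)$ has full measure when there are finitely many sinks.

Finally, suppose $X$ has infinitely many attractors. Each carries a dissipative measure, by Lemma \ref{volume}. A Hausdorff limit of distinct attractors is chain transitive, so it lies in a class $Q$. This class carries a dissipative measure and is not locally maximal. Hence $Q$ is wild, and $X$ has infinitely many sinks.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surf}]
Fix a nonempty open subset $U$ of the surface. The diffeomorphisms for which $U$ meets the basin of a hyperbolic attractor form an open set. By the Baire theorem, it suffices to show that this set is dense.

Let $f$ be a smooth diffeomorphism. Approximate its suspension field by a field $X$ satisfying Theorem \ref{main} on each component of the mapping torus. This field has no singularities, and its return map $g$ to the surface is $C^1$-close to $f$. The hyperbolic attractors of $X$ cut the surface in hyperbolic attractors of $g$. Since $\BB(X)$ is dense and invariant, one of their basins meets $U$.
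\end{proof}

\end{document}
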